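\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dimH}{\dim_{\textup H}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Leb}{Leb}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Diophantine approximation on planar curves beyond exponent one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $1/2\leq\tau<1$, the simultaneously $\tau$-approximable points have the same Hausdorff dimension on all planar curves of non-zero curvature. For $\tau>1$ the dimension depends on the curve, and we ask which values it takes. For $C^4$ curves it takes exactly the values in $[0,1/(1+\tau)]$. For $C^5$ curves and $\tau$ close to $1$ there is a gap: the values are $0$ and those in $[(2-\tau)/(1+\tau),1/(1+\tau)]$, and $0$ occurs only on rational conics without rational points.
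\end{abstract}

\maketitle

\section{Introduction}

\subsection{Well approximable points on a curve}

Let $I$ be a compact interval and let $f\in C^2(I)$ have nowhere vanishing second derivative. By a \emph{curve} we always mean the graph of such a function. For $\tau>0$ consider the inequality
\begin{equation}\label{approx}
\max\big\{|x-p/q|,\ |f(x)-r/q|\big\}<q^{-1-\tau},\qquad (p,r,q)\in\ZZ^2\times\NN .
\end{equation}
Let $U_m$ be the set of $x\in I$ for which \eqref{approx} has a solution with $q\geq m$, and let
\[
W_f(\tau)=\bigcap_{m}U_m .
\]
This set parametrises the simultaneously $\tau$-approximable points of the curve.

For small exponents its size is well understood. Dirichlet's theorem gives $W_f(1/2)=I$, and Beresnevich, Dickinson and Velani \cite{BDV07} proved the Jarn\'ik--Besicovitch type formula
\begin{equation}\label{bdv}
\dimH W_f(\tau)=\frac{2-\tau}{1+\tau}\qquad(1/2\leq\tau<1)
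\end{equation}
for all $C^3$ curves. See \cite{VV06,BZ10} for refinements and \cite{BV25} for a survey.

For $\tau>1$ there is no formula valid for all curves. On the circle $x^2+y^2=1$ the dimension is $1/(1+\tau)$ by \cite{DD01}, whereas on $x^2+y^2=3$ the set is empty, see \cite{BDV07}. On the graph of an integer polynomial of degree $d\geq 2$ the dimension is $2/(d(1+\tau))$ once $\tau>d-1$, see \cite{BDL10,S17}. In all these cases the curve is defined over $\QQ$ and the approximating rational points are forced to lie on it. This mechanism is not available for a general curve. We study the general case through the \emph{dimension spectrum}
\[
\Sigma_k(\tau)=\{\dimH W_f(\tau): f \text{ defines a curve of class } C^k\},
\]
where $k\geq2$. We allow $k=\infty$ and $k=\omega$ (analytic curves), and regard both as larger than every integer.

In Section \ref{sec:main} we prove that the right hand side of \eqref{bdv} is still a lower bound for $1<\tau<1+c$, where $c>0$ is an absolute constant. This holds for every $C^5$ curve except the arcs of rational conics without rational points, and no Diophantine condition is needed, see Theorem \ref{main}. We then show that every value between this bound and the upper bound $1/(1+\tau)$ is attained by a parabola, see Theorem \ref{parabolas}. The lower bound fails completely for $C^4$ curves, see Theorem \ref{rough}.

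In Section \ref{sec:spectrum} we combine these results to obtain
\[
\Sigma_k(\tau)=
\begin{cases}
\big[0,\frac1{1+\tau}\big] & \text{if $k\leq4$ and $\tau>1$, or if $k\geq5$ and $\tau\geq2$,}\\[4pt]
\{0\}\cup\big[\frac{2-\tau}{1+\tau},\frac1{1+\tau}\big] & \text{if $k\geq5$ and $1<\tau<1+c$.}
\end{cases}
\]
One case is not fully settled. For $k\geq5$ and $1+c\leq\tau<2$ we do not know whether values strictly between $0$ and $(2-\tau)/(1+\tau)$ occur. We also do not compute $c$, which comes from the effective equidistribution theorem of Lindenstrauss, Mohammadi, Wang and Yang \cite{LMWY25}.

\subsection{Counting and equidistribution}

We use four known results. Constants implied by $\ll$, $\asymp$ and $O(\cdot)$ may depend on the curve and on fixed exponents, but not on the scale. The first result is due to Huxley \cite[Chapter 4]{H96}, see also \cite[Section 1]{BDV07}.

\begin{thm}\label{huxley}
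For every curve and every $\varepsilon>0$, the number of rational points $(p/q,r/q)$ with $q\leq Q$, $p/q\in I$ and $|f(p/q)-r/q|\leq Q^{-2}$ is $O(Q^{1+\varepsilon})$.
\end{thm}

The second is the planar case of a theorem of Bernik, Kleinbock and Margulis \cite[Theorem 1.4]{BKM01}.

\begin{thm}\label{bkm}
Every interior point of $I$ has a neighbourhood $V$ with the following property. Let $0<\delta\leq1$, $K>0$ and $H\geq1$ satisfy $\delta KH\leq1$. Then the set of $x\in V$ for which some $\xi\in\ZZ^3$ satisfies
\[
|\xi_1f(x)+\xi_2x+\xi_3|<\delta,\qquad |\xi_1f'(x)+\xi_2|<K,\qquad 0<\max\{|\xi_1|,|\xi_2|\}<H
\]
has Lebesgue measure $\ll\max\{\delta,(\delta KH)^{1/3}\}^{1/3}$.
\end{thm}

Let $X=\SL_3(\RR)/\SL_3(\ZZ)$ be the space of unimodular lattices in $\RR^3$, with invariant probability measure $m_X$. Write $\Lambda^*$ for the dual of $\Lambda\in X$, and put
\[
\Phi_0(v)=v_2^2-2v_1v_3,\qquad
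a(T)=\begin{pmatrix}T&0&0\\0&1&0\\0&0&T^{-1}\end{pmatrix},\qquad
u(t)=\begin{pmatrix}1&t&t^2/2\\0&1&t\\0&0&1\end{pmatrix}.
\]
The form $\Phi_0$ has determinant $-1$ and is preserved by $a(T)$ and $u(t)$. Moreover, $u(t)a(T)=a(T)u(t/T)$.

\begin{thm}\label{km}
There are a compact set $\Omega\subset X$ and a constant $C_0$ with the following property. If $L\geq1$ and all non-zero vectors of $\Lambda$ and $\Lambda^*$ have length at least $C_0/L$, then $a(L)u(t)\Lambda\in\Omega$ for some $t\in[0,1]$.
\end{thm}

This is a special case of the quantitative non-divergence theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM98}. Indeed, the coordinates of $a(L)u(t)v$ are polynomials in $t$ of degree at most $2$, and the first of them shows that $\sup_{0\leq t\leq1}|a(L)u(t)v|\gg L|v|$. The same holds in $\bigwedge^2\RR^3$, which is isomorphic to $\RR^3$ as a representation of $\SO(\Phi_0)$.

The last result is the deepest.

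\begin{thm}\label{lmwy}
There are constants $A\geq1$, $\kappa>0$, $D\in\NN$ and $R_0$ such that, for all $\Lambda\in\Omega$, $R\geq R_0$ and $T\geq R^A$, at least one of the following holds.
\begin{enumerate}
\item[(E)] For all $\varphi\in C_c^\infty(X)$,
\[
\Big|\int_0^1\varphi(a(T)u(t)\Lambda)\,dt-\int\varphi\,dm_X\Big|\leq \mathcal S(\varphi)R^{-\kappa},
\]
where $\mathcal S$ is a fixed Sobolev norm of order $D$.
\item[(P)] There are $\lambda\in[1,R^A]$ and $h\in\SL_3(\RR)$ with $|h-\mathrm{Id}|\leq T^{-1/2}$ such that the form $v\mapsto\lambda\Phi_0(hv)$ has an integer matrix in a basis of $\Lambda$.
\end{enumerate}
\end{thm}

This is a weakened form of \cite[Theorem 1.1]{LMWY25}. There the second alternative says that $\Lambda$ is close to a lattice $h\Lambda$ whose $\SO(\Phi_0)^\circ$-orbit is periodic with volume at most $R$. We have enlarged $A$ to absorb powers of $R$ and $\log T$ in the distance. We have also used the standard fact that, on such a lattice, $\Phi_0$ is proportional to an integral form whose determinant is polynomially bounded in terms of the volume, see \cite[Section 17]{EMV09}.

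\subsection{Conics and separated sets}

A \emph{conic} is a set $\{(x,y):\Phi(y,x,1)=0\}$, where $\Phi$ is a non-degenerate indefinite real ternary quadratic form. The conic is \emph{rational} if $\Phi$ can be chosen with integer coefficients. It is \emph{anisotropic} if it is rational and $\Phi$ has no zero in $\ZZ^3\setminus\{0\}$. The following facts are classical, and (iv) is Monge's differential equation for conics.

\begin{lem}\label{conics}
Let $\tau>1$.
\begin{enumerate}
\item[(i)] An anisotropic conic contains no point $(x,f(x))$ with $x\in W_f(\tau)$.
\item[(ii)] If the graph of $f$ lies in a rational conic which is not anisotropic, then $\dimH W_f(\tau)\geq1/(1+\tau)$.
\item[(iii)] Every form defining a conic is a limit of forms defining anisotropic conics.
\item[(iv)] If $f''>0$, then the graph of $f$ lies in a conic if and only if $(f'')^{-2/3}$ is a polynomial of degree at most $2$.
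\end{enumerate}
\end{lem}

\begin{proof}
(i) If $\Phi$ is the integral form, then \eqref{approx} gives $1\leq|\Phi(r,p,q)|\ll q^{1-\tau}$, which bounds $q$.

(ii) The conic has a parametrisation by three integral binary quadratic forms. On a suitable parameter interval this is a bi-Lipschitz map into the curve which sends $i/j$ to a rational point with a common denominator $q\asymp j^2$. Let $\mu>2(1+\tau)$. The parameters $t$ with $|t-i/j|<j^{-\mu}$ infinitely often give points of $W_f(\tau)$. They form a set of dimension $2/\mu$ by the Jarn\'ik--Besicovitch theorem.

(iii) Round the coefficients of $n\Phi$ to get an integral form $\Phi_n=n\Phi+O(1)$ which is congruent to $v_1^2+v_2^2-3v_3^2$ modulo $9$. It has no primitive zero modulo $9$, and $\Phi_n/n\to\Phi$.

(iv) Solving for $y$ shows that the graph lies in a conic exactly when, up to adding an affine function, $f$ is a constant multiple of $x^2$, of $1/(x-d)$, or of $\sqrt{P(x)}$, where $\deg P\leq2$ and the discriminant $\Delta$ of $P$ is non-zero. Since $(\sqrt P)''=-\Delta P^{-3/2}/4$, these cases correspond to $(f'')^{-2/3}$ being a constant multiple of $1$, $(x-d)^2$ and $P$ respectively.
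\end{proof}

Our remaining lower bounds come from the next lemma. It is a version of the mass transference principle \cite{BV06} for general shapes, in the spirit of Koivusalo and Rams \cite{KR21}. We include the short proof.

\begin{lem}\label{spread}
Let $J$ be a compact interval, let $0<s<1$ and let $U_1,U_2,\ldots$ be subsets of $\RR$. Suppose that, for every $m$, almost every point of $J$ is the centre of arbitrarily short closed intervals $B$ with the following property. There are numbers $0<2\delta<\rho$ and a non-empty $\rho$-separated set $P$ such that the closed $\delta$-neighbourhood of $P$ lies in $B\cap U_m$ and
\begin{equation}\label{count}
\frac{|B|}{\#P}\leq\min\big\{\delta^s,\ \rho|B|^{s-1}\big\}.
\end{equation}
Then $\dimH\bigcap_mU_m\geq s$.
\end{lem}

\begin{proof}
For such a $B$, let $\nu_B$ be the uniform measure of total mass $|B|$ on the $\delta$-neighbourhood of $P$. Let $E\subset B$ be an interval. If $|E|\leq\delta$, then \eqref{count} gives $\nu_B(E)\leq\delta^{s-1}|E|\leq|E|^s$. Otherwise $E$ meets at most $|E|/\rho+2$ components of the neighbourhood, so $\nu_B(E)\leq|B|^{s-1}|E|+2\delta^s\leq3|E|^s$. Hence, for every interval $E$,
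\[
\nu_B(E)\leq3\min\{|E|,|B|\}^s .
\]

Fix $0<t<s$. We construct probability measures $\mu_m$ whose densities are step functions, starting with normalised Lebesgue measure $\mu_0$ on $J$. Suppose that the support of $\mu_m$ is a finite union of non-overlapping intervals $F$, and that its density on $F$ is $\omega_F$. Let $\ell>0$. By Vitali's theorem, the interior of each $F$ contains a finite disjoint family $\mathcal B_F$ of intervals which have the stated property for $U_{m+1}$, have length at most $\ell$, and have total length $\ell_F\geq|F|/(1+2^{-m})$. Put
\[
\mu_{m+1}=\sum_F\frac{\omega_F|F|}{\ell_F}\sum_{B\in\mathcal B_F}\nu_B .
\]
At most two of the chosen intervals meet a given interval $E$ without lying in it. Therefore
\[
\mu_{m+1}(E)\leq(1+2^{-m})\Big(\mu_m(E)+6\max_F\omega_F\,\ell^{s-t}|E|^t\Big)\leq(1+2^{-m})\mu_m(E)+2^{-m}|E|^t,
\]
provided $\ell$ is small enough. It follows that $\mu_m(E)\ll|E|^t$, uniformly in $m$ and $E$. The supports are nested compact sets, and that of $\mu_m$ lies in $U_m$. So any weak limit point is supported in $\bigcap_mU_m$ and obeys the same bound. The mass distribution principle \cite[Chapter 4]{F14} gives dimension at least $t$.
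\end{proof}

\section{Main results}\label{sec:main}

\subsection{Bounds for all curves}

The upper bound in our first theorem is a direct consequence of Huxley's estimate. The content of the theorem is the lower bound. As in \cite{E00,BDV07}, we attach a lattice to each short arc of the curve. We do not need equidistribution at every scale. It suffices that almost every point has infinitely many good scales, and we show that this can only fail on a rational conic.

\begin{thm}\label{main}
For every curve and every $\tau>1$,
\[
\dimH W_f(\tau)\leq\frac1{1+\tau}.
\]
Moreover, there is an absolute constant $c>0$ such that, if $f\in C^5(I)$ and its graph is not contained in an anisotropic conic, then
\[
\dimH W_f(\tau)\geq\frac{2-\tau}{1+\tau}\qquad(1<\tau<1+c).
\]
\end{thm}

\begin{proof}
Suppose that an interior point $x$ of $I$ satisfies \eqref{approx} with $Q/2<q\leq Q$ and $Q$ large. Then $p/q\in I$ and $|f(p/q)-r/q|\leq Q^{-2}$. By Theorem \ref{huxley}, $x$ lies in one of $O(Q^{1+\varepsilon})$ intervals of length $O(Q^{-1-\tau})$. Summing over dyadic $Q$ proves the upper bound.

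We turn to the lower bound. Replacing $f$ by $-f$ if necessary, assume that $f''>0$.

\smallskip
\emph{Step 1: reduction and parameters.} If the curve lies in a rational conic, then Lemma \ref{conics}(ii) applies. Otherwise we claim that there is a compact interval $J\subset I$ over which the curve meets each rational conic in finitely many points.

If the curve lies in a conic which is not rational, the claim follows from B\'ezout's theorem. If it lies in no conic, Lemma \ref{conics}(iv) gives an interval $J$ on which the continuous function $((f'')^{-2/3})'''$ has no zero. Suppose that the intersection with some conic accumulates at a point above $x\in J$. The conic is then tangent to the curve there, so it is locally the graph of an analytic function. By Rolle's theorem this function agrees with $f$ at $x$ up to and including the fifth derivative. Lemma \ref{conics}(iv) now gives $((f'')^{-2/3})'''(x)=0$, a contradiction. This proves the claim.

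With the constants of Theorem \ref{lmwy}, put
\[
c=\min\Big\{\frac13,\ \frac{\kappa}{2000A(D+1)}\Big\}.
\]
Let $1<\tau<1+c$ and $0<s<(2-\tau)/(1+\tau)$, so that $s<1/2$. Choose $\sigma\in(\tau,1+c)$ and $0<\theta\leq1/200$ with
\begin{equation}\label{theta}
3\theta<2-\sigma-s(1+\sigma).
\end{equation}
For $n\in\NN$ we use the scales
\[
N=2^n,\quad L=N^{3\theta},\quad T=N^{1/5},\quad R=N^{1/(1000A)},\quad M=NLT,\quad \eta=M^{1-\sigma}.
\]
Note that $N\leq M\leq N^{5/4}$.

\smallskip
\emph{Step 2: the lattices.} For $x\in J$ put $b=f''(x)^{1/3}\asymp1$, and define $g_x\in\SL_3(\RR)$ by
\[
g_x(r,p,q)=b\,\Big(\frac{r-qf(x)-f'(x)(p-qx)}{f''(x)},\ p-qx,\ q\Big).
\]
Let $f_x$ be the quadratic Taylor polynomial of $f$ at $x$. For $q\neq0$ we have
\begin{equation}\label{taylor}
\Phi_0\big(g_x(r,p,q)\big)=\frac{2q^2}{b}\big(f_x(p/q)-r/q\big).
\end{equation}
Let $\Lambda_n=a(N)g_x\ZZ^3$. Its dual consists of the vectors
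\[
b^{-1}\Big(\xi_1f''(x)/N,\ \ \xi_1f'(x)+\xi_2,\ \ N\big(\xi_1f(x)+\xi_2x+\xi_3\big)\Big),\qquad \xi\in\ZZ^3.
\]
If $n$ is large and a non-zero one has length less than $N^{-\theta}$, then $x$ satisfies the system in Theorem \ref{bkm} with $\delta\asymp N^{-1-\theta}$, $K\asymp N^{-\theta}$ and $H\asymp N^{1-\theta}$. Locally this happens on a set of measure $O(N^{-\theta/3})$, which is summable in $n$. By the Borel--Cantelli lemma and Step 1, almost every interior point $x$ of $J$ has the following two properties:
\begin{itemize}
\item for all large $n$, every non-zero vector of $\Lambda_n^*$ has length at least $N^{-\theta}$;
\item the point $(x,f(x))$ lies on no rational conic.
\end{itemize}
Fix such an $x$, and let $n$ be large. By Mahler's duality and Minkowski's second theorem, $\Lambda_n$ has a basis of vectors of length $O(N^\theta)$, and its non-zero vectors have length $\gg N^{-2\theta}$. Theorem \ref{km} gives $t_n\in[0,1]$ with
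\[
\Lambda_n'=a(L)u(t_n)\Lambda_n\in\Omega .
\]
We apply Theorem \ref{lmwy} to $\Lambda'_n$ with the parameters $R$ and $T$.

\smallskip
\emph{Step 3: alternative} (E) \emph{holds for infinitely many $n$.} Suppose not. Then (P) holds for all large $n$, with some $\lambda=\lambda_n\leq N^{1/1000}$ and some matrix $h$. Put $h_n=(a(L)u(t_n))^{-1}h\,a(L)u(t_n)$, so that
\[
|h_n-\mathrm{Id}|\ll L^2T^{-1/2}\leq N^{-1/20}.
\]
Since $a(L)u(t_n)$ preserves $\Phi_0$, the form
\[
\Psi_n(w)=\lambda_n\Phi_0\big(h_na(N)g_xw\big)
\]
has an integer matrix in every basis of $\ZZ^3$. We can also write
\[
\Psi_{n+1}(w)=\lambda_{n+1}\Phi_0\big(h_n'a(N)g_xw\big),\qquad h_n'=a(2)^{-1}h_{n+1}a(2)=\mathrm{Id}+O(N^{-1/20}).
\]
Take the basis of $\ZZ^3$ which corresponds to the short basis of $\Lambda_n$. In this basis the form $w\mapsto\Phi_0(a(N)g_xw)$ has a matrix $S=O(N^{2\theta})$, and $\Psi_n$ and $\Psi_{n+1}$ have the integer matrices
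\[
\lambda_n\big(S+O(N^{2\theta-1/20})\big)\qquad\text{and}\qquad\lambda_{n+1}\big(S+O(N^{2\theta-1/20})\big).
\]
View these as two vectors in $\ZZ^9$. Their $2\times2$ minors are integers of size
\[
O\big(\lambda_n\lambda_{n+1}N^{4\theta-1/20}\big)=O\big(N^{1/500+1/50-1/20}\big)=o(1),
\]
and so they vanish for large $n$. Thus $\Psi_n/\lambda_n$ and $\Psi_{n+1}/\lambda_{n+1}$ are proportional. Both are ternary forms of determinant $-1$, so they are equal.

Consequently $\Psi_n/\lambda_n$ is eventually a fixed form $\Psi$, which defines a rational conic. Write $e_3=(0,0,1)$. Since $a(N)g_x(f(x),x,1)=bN^{-1}e_3$, we have $\Psi(f(x),x,1)=O(N^{-2})$ for all large $n$. So $(x,f(x))$ lies on this conic, contrary to the choice of $x$.

\smallskip
\emph{Step 4: alternative} (E) \emph{gives many separated rational points.} Fix a small neighbourhood of the identity in $\SL_3(\RR)$ on which $g\mapsto g\ZZ^3$ is injective and $|ge_3-e_3|\leq1/2$. Let $\chi$ be a smooth function with compact support in this neighbourhood, with $0\leq\chi\leq1$ and $\chi(\mathrm{Id})=1$. Let $\psi$ be a smooth function supported in $[-1,1]$, with $0\leq\psi\leq1$ and $\psi(0)=1$. Define
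\[
\varphi(g\ZZ^3)=\chi(g)\,\psi\big(\Phi_0(ge_3)/\eta\big)
\]
for $g$ in the neighbourhood, and $\varphi=0$ elsewhere. The function $g\mapsto\Phi_0(ge_3)$ vanishes at the identity and has non-zero derivative there. Hence $\int\varphi\,dm_X\gg\eta$. Also $\mathcal S(\varphi)\ll\eta^{-D}$, and the choice of $c$ gives
\[
\eta^{-D-1}\leq N^{5c(D+1)/4}\leq R^{5\kappa/8}.
\]
So, if $n$ is large and (E) holds, then $\varphi(a(T)u(t)\Lambda_n')>0$ for all $t$ in a set $\mathcal T\subset[0,1]$ of measure $\gg\eta$.

Put $y(t)=t_n/N+tT/M$, which lies in $[0,2/N]$. Then
\[
a(T)u(t)\Lambda_n'=a(M)u(y(t))g_x\ZZ^3.
\]
Thus for each $t\in\mathcal T$ there is $(r,p,q)\in\ZZ^3$ such that $v=a(M)u(y(t))g_x(r,p,q)$ satisfies $|v-e_3|\leq1/2$ and $|\Phi_0(v)|\leq\eta$. Here $v_3=bq/M$ and $v_2=b(p-qx+qy(t))$. Therefore $q>0$ and
\begin{equation}\label{position}
q\asymp M,\qquad |p/q-x+y(t)|\ll 1/M.
\end{equation}
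In particular $|p/q-x|\leq3/N$. By \eqref{taylor} and Taylor's theorem,
\begin{equation}\label{near}
|f(p/q)-r/q|\ll\eta M^{-2}+N^{-3}\ll M^{-1-\sigma},
\end{equation}
where we used $M^{1+\sigma}\leq N^{35/12}$.

The points $x-y(t)$ with $t\in\mathcal T$ form a set of measure $\gg\eta T/M$. By \eqref{position}, this set lies in the $O(1/M)$-neighbourhood of the fractions $p/q$ just found. So these fractions contain a $(1/M)$-separated set $P$ with $\#P\gg\eta T$.

\smallskip
\emph{Step 5: conclusion.} Take $B=[x-4/N,x+4/N]$, $\rho=1/M$ and $\delta=M^{-1-\sigma}$. Since $\sigma>\tau$, \eqref{position} and \eqref{near} show that the $\delta$-neighbourhood of $P$ lies in $B\cap U_m$ once $n$ is large in terms of $m$. Moreover,
\[
\frac{|B|}{\#P}\ll\frac1{NT\eta}=LM^{\sigma-2}.
\]
This is $o(\delta^s)$ by \eqref{theta}. It is also $o(\rho|B|^{s-1})$, because $LM^{\sigma-1}\leq N^{3/200+5/12}$ and $1-s>1/2$. Hence \eqref{count} holds for infinitely many $n$. Lemma \ref{spread} gives $\dimH W_f(\tau)\geq s$, and we let $s$ increase to $(2-\tau)/(1+\tau)$.
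\end{proof}

\begin{remark}
The lower bound applies to every arc of non-zero curvature on $y=e^x$, on $x^2+y^2=\sqrt2$, on a Fermat curve of degree at least $3$, or on the graph of a polynomial of degree $d\geq3$. In the last case $2-\tau>2/d$, so the formula $2/(d(1+\tau))$ of \cite{BDL10} does not extend to all $\tau>1$.
\end{remark}

\subsection{Sharpness of the bounds}

One might expect that the two bounds in Theorem \ref{main} are the only positive values taken on conics, the upper one in the rational case and the lower one otherwise. In fact everything in between occurs, for every $\tau>1$. We use parabolas which are very close to rational ones along a sparse sequence of scales and are otherwise random.

\begin{thm}\label{parabolas}
Let $\tau>1$, and let $s>0$ satisfy
\[
\frac{2-\tau}{1+\tau}\leq s\leq\frac1{1+\tau}.
\]
Then there is $\alpha\in[1,2]$ such that the function $f(x)=\alpha x^2$ on $[1,2]$ has $\dimH W_f(\tau)=s$.
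\end{thm}

\begin{proof}
Write $s=(1-\gamma)/(1+\tau)$, so that $0\leq\gamma<1$ and $\gamma\leq\tau-1$. If $\gamma=0$, take $\alpha=1$ and use Lemma \ref{conics}(ii) and Theorem \ref{main}. From now on $\gamma>0$.

Put $\alpha_0=5/4$ and $\eta_0=1/2$. For $k\geq1$ choose in turn a prime $w_k\geq11$ with $\log w_k\geq1/\eta_{k-1}$, and put
\[
Q_k=w_k^{1/\gamma},\qquad \eta_k=Q_k^{-1-\tau}\leq w_k^{-2}.
\]
Given $\alpha_{k-1}$, choose $\alpha_k=u_k/w_k$ uniformly at random among the multiples of $1/w_k$ in $[\alpha_{k-1},\alpha_{k-1}+\eta_{k-1}/2]$. There are at least $\eta_{k-1}w_k/4$ of these. The limit $\alpha=\lim\alpha_k$ satisfies $0\leq\alpha-\alpha_k\leq\eta_k$ for all $k\geq0$. In particular $w_k<u_k<2w_k$.

\smallskip
\emph{The lower bound holds for every outcome.} Let $H=Q_k^{(1-\gamma)/2}/4$. Suppose that $j\leq H$, that $x$ and $i/j$ lie in $[1,2]$, and that $|x-i/j|\leq\eta_k$. The rational point $(i/j,\alpha_ki^2/j^2)$ has the common denominator $q=w_kj^2\in[w_k,Q_k/16]$, and
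\[
|\alpha x^2-\alpha_ki^2/j^2|\leq12\eta_k<q^{-1-\tau}.
\]
So $x\in U_m$ whenever $w_k\geq m$.

Let $B\subset[1,2]$ be any closed interval of length $H^{-1/2}$. Let $P$ be the set of reduced fractions in the middle half of $B$ whose denominator is a prime in $[H/2,H]$. This set is $H^{-2}$-separated, and $|B|/\#P\ll H^{-2}\log H$. Since $\eta_k^s\asymp H^{-2}$, condition \eqref{count} holds for large $k$ with $\rho=H^{-2}$, $\delta=\eta_k$ and any fixed exponent in $(0,s)$. Lemma \ref{spread} gives $\dimH W_f(\tau)\geq s$.

\smallskip
\emph{The upper bound holds almost surely.} Write $\|\cdot\|$ for the distance to the nearest integer. Suppose that \eqref{approx} holds with $Q\leq p<2Q$ and $Q$ large. Then $q\asymp r\asymp Q$ and
\[
|\alpha p^2-rq|\leq\Delta:=C Q^{1-\tau}
\]
for a constant $C=C(\tau)$. Thus $p$ determines $rq$, and by the divisor bound it determines $q$ up to $O(Q^\varepsilon)$ choices. Let
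\[
Z(Q)=\#\{Q\leq p<2Q:\|\alpha p^2\|\leq\Delta\}.
\]
The points $x$ in question are covered by $O(Q^\varepsilon Z(Q))$ intervals of length $O(Q^{-1-\tau})$. We will prove that
\begin{equation}\label{moment}
\mathbb E\,Z(Q)\ll Q^{1-\gamma}\log Q .
\end{equation}
For $s'>s$ and small $\varepsilon$, the sum of $Q^{\varepsilon}Z(Q)Q^{-(1+\tau)s'}$ over dyadic $Q$ then has finite expectation. Hence $\dimH W_f(\tau)\leq s$ almost surely.

Given a large $Q$, choose $k$ with $w_k\leq Q^{2+2\tau}<w_{k+1}$, and write $w=w_k$ and $\eta=\eta_k$. Each value of $u_k$ has probability at most $4/(\eta_{k-1}w)\ll w^{-1}\log Q$. Fix $p\in[Q,2Q)$. Since $p^2/w_{k+1}\leq\Delta$, the event $\|\alpha p^2\|\leq\Delta$ implies that $\|\beta p^2\|\leq2\Delta$ for all $\beta\in[\alpha_{k+1},\alpha_{k+1}+1/w_{k+1}]$. Given $\alpha_k$, the possible intervals of this form are equally likely, do not overlap, lie in $[\alpha_k,\alpha_k+\eta]$, and have total length at least $\eta/4$. Substituting $y=(\beta-\alpha_k)p^2$ and writing $Y=\eta p^2$, we obtain
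\begin{equation}\label{prob}
\PP\big(\|\alpha p^2\|\leq\Delta\big)\ll\frac{\log Q}{wY}\sum_{u=1}^{w-1}\Leb\big\{y\in[0,Y]:\|up^2/w+y\|\leq2\Delta\big\}.
\end{equation}
For every $v\in\NN$ we have
\begin{equation}\label{grid}
\sum_{j\in\ZZ\setminus\{0\}}\Leb\{y\in[0,Y]:|y-j/v|\leq2\Delta\}\leq2v(Y+2\Delta)\min\{Y,4\Delta\}\ll vY\Delta.
\end{equation}

If $w\nmid p$, then $up^2$ runs through the non-zero residues modulo $w$. So \eqref{grid} with $v=w$ shows that \eqref{prob} is $O(\Delta\log Q)$. If $w\mid p$, we use \eqref{grid} with $v=1$ and add the term $j=0$. This bounds \eqref{prob} by a constant times
\[
\big(\Delta+\min\{1,\Delta/Y\}\big)\log Q .
\]
Now $\Delta/Y\asymp(Q_k/Q)^{1+\tau}$, so $\min\{1,\Delta/Y\}\ll(Q_k/Q)^\gamma=wQ^{-\gamma}$. At most $2Q/w$ of the integers $p$ are multiples of $w$. Therefore
\[
\mathbb E\,Z(Q)\ll\big(Q^{2-\tau}+Q^{1-\gamma}\big)\log Q.
\]
Since $\gamma\leq\tau-1$, this is \eqref{moment}.
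\end{proof}

\subsection{Sharpness of the smoothness assumption}

The fifth derivative was used only in Step 1 of the proof of Theorem \ref{main}, and it plays no part in \eqref{bdv}. Nevertheless it is needed. The reason is that conics have five parameters, which leaves enough freedom to build a $C^4$ curve almost entirely out of arcs of anisotropic conics.

\begin{thm}\label{rough}
Let $f\in C^\infty([0,1])$ satisfy $f''>0$, let $K\subset[0,1]$ be compact (possibly empty), and let $\varepsilon_0>0$. Then there is $g\in C^4([0,1])$ with $g''>0$, $\|g-f\|_{C^4}<\varepsilon_0$ and $g=f$ on $K$, such that
\[
\dimH\big(W_g(\tau)\setminus K\big)=0\qquad\text{for all }\tau>1.
\]
\end{thm}

\begin{proof}
The construction iterates the following claim.

\smallskip
\emph{Claim.} Let $E\subset[0,1]$ be a compact interval, let $F\in C^\infty(E)$ satisfy $F''>0$, and let $\varepsilon>0$. Then there are a smooth function $\phi$, compactly supported in the interior of $E$, and finitely many disjoint closed intervals in the interior of $E$, called \emph{frozen}, such that:
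\begin{itemize}
\item $\|\phi\|_{C^4}<\varepsilon$;
\item over each frozen interval, the graph of $F+\phi$ lies in an anisotropic conic;
\item the complementary intervals $E'\subset E$ satisfy $\sum|E'|^\varepsilon<\varepsilon$.
\end{itemize}

To prove the claim, first fix a smooth cut-off function $\chi$, compactly supported in the interior of $E$, which equals $1$ outside two end intervals. Take these so short that the $\varepsilon$-th powers of their lengths have sum less than $\varepsilon/2$.

Let $h=(F'')^{-2/3}$ and divide $E$ into $n$ equal parts. Around the division points choose intervals so short that the $\varepsilon$-th powers of their lengths also have sum less than $\varepsilon/2$. There is a smooth function $\psi_n$ which is locally constant outside these intervals and satisfies $\sup|\psi_n-h''|\ll1/n$. Define $h_n$ and $F_n$ by
\[
h_n''=\psi_n,\qquad F_n''=h_n^{-3/2},
\]
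with the same values and first derivatives at the left endpoint of $E$ as $h$ and $F$ respectively. Then $h_n\to h$ in $C^2$. So $h_n>0$ for large $n$, and $F_n\to F$ in $C^4$. Fix $n$ such that $\phi_0=\chi\cdot(F_n-F)$ has $\|\phi_0\|_{C^4}<\varepsilon/2$.

On each interval where $\chi=1$ and $\psi_n$ is constant, $h_n$ is a polynomial of degree at most $2$. By Lemma \ref{conics}(iv), the graph of $F+\phi_0$ over such an interval lies in a conic. Shrink these intervals slightly to obtain the frozen intervals, keeping $\sum|E'|^\varepsilon<\varepsilon$. The frozen intervals then have disjoint compact neighbourhoods over which the graph is still an arc of a conic. Such an arc has no vertical tangent. By Lemma \ref{conics}(iii) and the implicit function theorem, it is a $C^4$ limit of arcs of anisotropic conics over the same interval. Insert these arcs using fixed cut-off functions which equal $1$ on the frozen intervals and are supported inside the neighbourhoods. If the arcs are close enough, this changes $\phi_0$ by less than $\varepsilon/2$ in $C^4$. The claim follows.

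\smallskip
We may assume that $\varepsilon_0<\min f''$. Write $[0,1]\setminus K$ as the union of a countable family $\mathcal E_0$ of non-overlapping compact intervals. Given $\mathcal E_n$, choose numbers $\varepsilon_E>0$ with
\[
\sum_{E\in\mathcal E_n}\varepsilon_E\leq2^{-n-2}\varepsilon_0.
\]
On each $E\in\mathcal E_n$, apply the claim with parameter $\varepsilon_E$ to the sum of $f$ and the corrections made so far. Only finitely many of these corrections affect $E$, so this sum is smooth on $E$, and its second derivative is positive. Let $\mathcal E_{n+1}$ consist of the closures of all the resulting complementary intervals.

Let $g$ be the sum of $f$ and all the corrections. The series converges in $C^4$, and we have $\|g-f\|_{C^4}<\varepsilon_0$, $g''>0$ and $g=f$ on $K$. Once an interval is frozen, later corrections vanish on it. By Lemma \ref{conics}(i), frozen intervals are therefore disjoint from $W_g(\tau)$ for all $\tau>1$. So $W_g(\tau)\setminus K$ is covered by $\mathcal E_{n+1}$ for every $n$. Given $t>0$, for all large $n$ we have $\varepsilon_E\leq t$ for every $E\in\mathcal E_n$, and then
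\[
\sum_{E'\in\mathcal E_{n+1}}|E'|^t\leq\sum_{E\in\mathcal E_n}\varepsilon_E\leq2^{-n-2}\varepsilon_0 .
\]
Hence $W_g(\tau)\setminus K$ has dimension $0$.
\end{proof}

\section{The dimension spectrum of planar curves}\label{sec:spectrum}

For $1/2\leq\tau<1$ and $k\geq3$, formula \eqref{bdv} says that $\Sigma_k(\tau)$ is a single point. The results of Section \ref{sec:main} describe what replaces this point when $\tau>1$. Put
\[
\Sigma^*(\tau)=\{0\}\cup\Big[\frac{\max\{0,2-\tau\}}{1+\tau},\ \frac1{1+\tau}\Big].
\]

\begin{thm}\label{spectrum}
Let $\tau>1$, and let $c$ be the constant in Theorem \ref{main}.
\begin{enumerate}
\item[(i)] If $2\leq k\leq4$, then $\Sigma_k(\tau)=[0,1/(1+\tau)]$.
\item[(ii)] If $k\geq5$, then $\Sigma^*(\tau)\subset\Sigma_k(\tau)\subset[0,1/(1+\tau)]$, and every value in $\Sigma^*(\tau)$ is attained by an arc of a conic.
\item[(iii)] If $k\geq5$, and either $\tau<1+c$ or $\tau\geq2$, then $\Sigma_k(\tau)=\Sigma^*(\tau)$.
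\end{enumerate}
\end{thm}

\begin{proof}
The upper bound in Theorem \ref{main} gives $\Sigma_k(\tau)\subset[0,1/(1+\tau)]$ for all $k\geq2$.

(i) Let $f(x)=x^2$ on $[0,1]$. By Lemma \ref{conics}(ii), the Borel set $W_f(\tau)$ has dimension $1/(1+\tau)$. For $0\leq s<1/(1+\tau)$ it contains a compact set $K$ of dimension $s$, see \cite[Theorem 4.10]{F14}. Apply Theorem \ref{rough} to $f$ and $K$. Since $g=f$ on $K$, we have $K\subset W_g(\tau)$, and so $\dimH W_g(\tau)=s$.

(ii) The value $0$ is attained on an anisotropic conic by Lemma \ref{conics}(i). The positive values in $\Sigma^*(\tau)$ are attained by Theorem \ref{parabolas}.

(iii) If $\tau\geq2$, the outer sets in (ii) coincide. If $\tau<1+c$, then Theorem \ref{main} and Lemma \ref{conics}(i) show that $W_f(\tau)$ is either empty or of dimension at least $(2-\tau)/(1+\tau)$.
\end{proof}

The description would be complete for all $k$ and all $\tau>1$ if the following question had a positive answer.

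\begin{ques}
Does Theorem \ref{main} hold with $c=1$?
\end{ques}

This is likely to be difficult even for conics. Let $\Phi$ be a non-degenerate indefinite ternary form which is not proportional to a rational form. A positive answer would give, for every $\varepsilon>0$, infinitely many primitive $v\in\ZZ^3$ with $|\Phi(v)|<|v|^{-1+\varepsilon}$. This is the exponent that volume considerations predict in the quantitative Oppenheim problem, and it is far beyond what Theorem \ref{lmwy} provides.

\end{document}
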